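\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Removable singularities of stable minimal surfaces:\\ the threshold is logarithmic capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Meeks, P\'erez and Ros conjectured that a stable minimal surface in $\R^3$ which is complete outside a closed set of zero length has a plane as its closure. They proved this for embedded surfaces and countable closed sets, by showing that stable minimal laminations extend across such sets.

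This paper shows that the conjecture is false and that the right hypothesis is zero logarithmic capacity. Our main theorem states that a minimal lamination with stable leaves extends across every closed set of zero logarithmic capacity. No bound on area or topology is assumed, and the leaves need not be proper. It follows that a two-sided embedded stable minimal surface, complete outside such a set, has a plane as its closure. Both conclusions fail for suitable sets of Hausdorff dimension zero, which can be built from any given planar set of dimension zero and positive capacity.
\end{abstract}

\section{Introduction}\label{s1}

\subsection{A brief review of the literature}

A two-sided minimal surface $M\subset\R^3$ with second fundamental form $A$ is \emph{stable} if the Schr\"odinger operator $-\Delta-|A|^2$ is nonnegative:
\begin{equation}\label{stab}
\int_M |A|^2\varphi^2\le\int_M|\nabla\varphi|^2\qquad\text{for all Lipschitz }\varphi\text{ with compact support.}
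\end{equation}
We call a one-sided surface stable if its two-sided cover is stable. By the theorem of Fischer-Colbrie and Schoen \cite{FCS}, do Carmo and Peng \cite{dCP}, and Pogorelov \cite{Pog}, a complete stable minimal surface is a plane. Limits of embedded minimal surfaces often contain stable pieces which are complete only in the following weaker sense.

\begin{definition}
Let $S\subset\R^3$ be closed. A surface $M\subset\R^3\setminus S$ is \emph{complete outside $S$} if every divergent path in $M$ of finite length converges to a point of $S$.
\end{definition}

When $S$ is a single point, a stable surface complete outside $S$ is still flat. This was shown by Colding and Minicozzi \cite{CM5} and by Meeks, P\'erez and Ros \cite{MPR2}; related earlier work is due to Gulliver and Lawson \cite{GL}. Meeks, P\'erez and Ros proposed the following \emph{Removable Singularity Conjecture for Stable Minimal Surfaces} (see the problem lists in \cite{MP1,MP2}):

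\medskip
{\it If $S\subset\R^3$ is closed and has zero one-dimensional Hausdorff measure, and $M\subset\R^3\setminus S$ is a connected stable minimal surface which is complete outside $S$, then the closure of $M$ is a plane.}
\medskip

For embedded surfaces they proved this when $S$ is countable \cite{MPR2}. Their proof removes isolated singular points of a stable minimal lamination and then applies Baire's theorem, so it gives no information on a perfect set $S$. We know of no result for general laminations beyond the countable case. Other removability theorems assume more about the surface. Minimal graphs extend across sets of zero length, by Nitsche \cite{Nit} and De Giorgi and Stampacchia \cite{DGS}. The regularity theory of Schoen and Simon \cite{SS} and Wickramasekera \cite{Wic} applies when the area is locally finite.

We show that the decisive quantity is capacity.

\begin{definition}
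A compact set $K\subset\R^3$ is \emph{polar}, or has \emph{zero logarithmic capacity}, if
$\iint\log\frac1{|x-y|}\,d\mu(x)\,d\mu(y)=+\infty$ for every probability measure $\mu$ on $K$. A relatively closed subset of an open set is polar if all its compact subsets are polar.
\end{definition}

The kernel is the logarithmic one, not the Newtonian kernel of $\R^3$. Countable closed sets are polar. So are many perfect sets, for instance a Cantor set whose $n$-th stage consists of $2^n$ intervals of length $\exp(-2^n)$.

\begin{theorem}\label{main}
Let $\Omega\subset\R^3$ be open and let $S$ be a relatively closed polar subset of $\Omega$. Let $\cL$ be a minimal lamination of $\Omega\setminus S$ with stable leaves. Then the closure of $\cL$ in $\Omega$ is a minimal lamination of $\Omega$ with stable leaves. If $\Omega=\R^3$, it is a union of parallel planes.
\end{theorem}

\begin{theorem}\label{conj}
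\begin{enumerate}
\item[{\rm\bf(i)}] Let $S\subset\R^3$ be closed and polar. If $M$ is a connected embedded stable minimal surface which is complete outside $S$, then the closure of $M$ is a plane.
\item[{\rm\bf(ii)}] Both {\rm(i)} and the extension statement of theorem \ref{main} become false if ``polar'' is replaced by ``of Hausdorff dimension zero''. In particular, the conjecture above is false, even for embedded surfaces.
\end{enumerate}
\end{theorem}

Part (ii) is elementary: deleting a set of positive capacity imposes a Dirichlet condition, which can make the Jacobi operator nonnegative. The work lies in theorem \ref{main}. On a surface of finite area, a polar set can be cut off in \eqref{stab} at no cost. A leaf of $\cL$, however, may wind infinitely often around each of infinitely many parts of $S$, and then the cut-off functions have infinite energy. This difficulty is real, since for immersed surfaces statement (i) fails already for finite $S$ (example \ref{imm}).

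The proof uses a logarithmic potential $U$ which is infinite on $S$. We show that a ball in which $\cL$ is not flat leads to a smaller ball with the same property, at a summable cost in $U$. Repeating this would produce a singular point at which $U$ is finite.

Our two-point estimates combine the doubling of variables of Ishii and Lions \cite{IL} with an idea of Neel \cite{Neel1,Neel2}, who coupled Brownian motions on two minimal surfaces to control their distance in $\R^3$. The Lipschitz bound in \S\ref{s4} is an analogue of Solomon's theorem for minimal foliations \cite{Sol}. Lemma \ref{twoconst} adapts the classical two-constants theorem. The results of \cite{MPR1,MPR2} are applied to a blow-up limit.

\medskip
{\bf Notations:}
\begin{enumerate}
\item[(i)] $B_r(x)$ is an open ball in $\R^3$, and $B_r=B_r(0)$.
\item[(ii)] $\|\nu\|$ is the total mass of a measure $\nu$.
\item[(iii)] For points $x,y$ of a lamination, $\angle(x,y)\in[0,\pi/2]$ is the angle between the normal lines at $x$ and $y$.
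\item[(iv)] For sets, $\cL_j\to\cK$ means that every point of $\cK$ is a limit of points $x_j\in\cL_j$, and that every subsequential limit of such points lies in $\cK$. Every sequence of sets has a subsequence which converges in this sense.
\end{enumerate}

\subsection{Contents of the paper}

In \S\ref{s2} we collect the facts about laminations and potentials that we need.

\smallskip
In \S\ref{s3} we estimate the oscillation of the normal on the set where a potential is small.

\smallskip
In \S\ref{s4} we show that limits of nearly horizontal laminations, with exceptional sets of vanishing capacity, are minimal laminations, and that stability passes to the limit.

\smallskip
In \S\ref{s5} we show that flatness at all small scales improves itself.

\smallskip
\S\ref{s6} contains the descent to smaller balls and the proof of theorem \ref{main}.

\smallskip
Theorem \ref{conj} and some further consequences are proved in \S\ref{s7}.

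\section{Some Preliminaries}\label{s2}

\subsection{Minimal laminations}

A \emph{minimal lamination} of an open set $O\subset\R^3$ is a relatively closed set $\cL\subset O$, partitioned into connected injectively immersed minimal surfaces called leaves, which is locally a compact family of disjoint minimal graphs over a disc. Its tangent plane is continuous on $\cL$. A leaf is a \emph{limit leaf} if one of its local graphs is a limit of other graphs of the family; all of them then have this property. We call $\cL$ stable if all its leaves are stable.

\begin{theorem}\label{known}
\begin{enumerate}
\item[{\rm\bf(i)}] {\rm\cite{FCS}} A noncompact two-sided minimal surface is stable if and only if it carries a positive solution of $\Delta u+|A|^2u=0$. Hence stability passes to open subsets and to covers.
\item[{\rm\bf(ii)}] {\rm\cite{Sch}} On a stable minimal surface, $|A(x)|\le C/r$ whenever the intrinsic ball of radius $r$ about $x$ has compact closure.
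\item[{\rm\bf(iii)}] {\rm\cite{MPR1}} Every limit leaf of a minimal lamination is stable.
\item[{\rm\bf(iv)}] {\rm\cite{MPR2}} A minimal lamination of $B_r(p)\setminus\{p\}$ on which $|A(x)|\,|x-p|$ is bounded near $p$ extends to a minimal lamination of $B_r(p)$.
\end{enumerate}
\end{theorem}

\begin{corollary}[\cite{MPR2}]\label{discrete}
If $P\subset\R^3$ is locally finite, the closure of a stable minimal lamination of $\R^3\setminus P$ is a union of parallel planes.
\end{corollary}
\begin{proof}
The lamination extends to $\R^3$ by (ii) and (iv). The extended leaves are complete, and logarithmic cut-offs at the added points show that they are stable. So they are planes, and disjoint planes are parallel.
\end{proof}

If $F$ is a smooth function on an open subset of $\R^3$, its Laplacian on a minimal surface is $D^2F(e_1,e_1)+D^2F(e_2,e_2)$, where $e_1,e_2$ is an orthonormal tangent basis. In particular $\Delta|x-a|^2=4$, and $\log(\delta^2+|x-a|^2)$ is subharmonic for each $\delta\ge0$.

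Where the tangent plane is not vertical, we orient the leaves by the upward unit normal $N$ and put
$$
g=\frac{N_1-iN_2}{1+N_3}.
$$
This function is holomorphic on the leaves. With $z=x_1+ix_2$, the tangent plane is given by
\begin{equation}\label{plane}
dx_3=-\frac{2\re(g\,dz)}{1-|g|^2}.
\end{equation}
For nearly horizontal tangent planes, $|g(x)-g(y)|$ is comparable to $\angle(x,y)$.

\subsection{Logarithmic potentials}

For a finite measure $\mu$ with compact support and $r>0$, set
$$
U(x)=\int\log\frac1{|x-w|}\,d\mu(w),\qquad U(x,r)=\int\log\frac1{r+|x-w|}\,d\mu(w),
$$
$$
m(x,r)=\int\frac r{r+|x-w|}\,d\mu(w).
$$
Then $U(x,r)$ increases to $U(x,0):=U(x)$ as $r\downarrow0$, and
\begin{equation}\label{der}
-r\,\partial_rU(x,r)=m(x,r),\qquad r\,|\nabla_xU(x,r)|\le m(x,r),\qquad \mu(B_{2r}(x))\le3m(x,r).
\end{equation}
Comparing the integrands separately inside and outside $B_{2r}(x)$ gives
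\begin{equation}\label{loc}
\Big|U(y)-U(x,r)-\int_{B_{2r}(x)}\log\frac{4r}{|y-w|}\,d\mu(w)\Big|\le6\,m(x,r)
\end{equation}
for $y\in B_r(x)$ with $U(y)<\infty$. A dilation of $\R^3$ preserves $m$ and changes $U$ by an additive constant.

\begin{definition}
We say that $\mu$ is \emph{adapted} to $\cL$ in an open set $O$ if, with $S=O\cap\operatorname{supp}\mu$, we have $U=+\infty$ on $S$ and $\cL\cap O$ is a minimal lamination of $O\setminus S$.
\end{definition}

In this case $U$ is smooth and superharmonic on the leaves, and it is continuous as a map from $O$ to $(-\infty,+\infty]$. Adapted measures are supplied by Evans' theorem, whose proof is recalled in the appendix.

\begin{lemma}\label{evans}
A nonempty compact polar set $K$ is the support of a probability measure with $U=+\infty$ on $K$.
\end{lemma}

Near any point of $\cL$ there are points of $\cL$ at which the potential is not much above its average.

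\begin{lemma}\label{good}
Let $\mu$ be adapted to $\cL$ in $O$, let $y\in\cL$ and let $\overline{B}_s(y)\subset O$. Then there is $z\in\cL$ with $|z-y|=s$ and $U(z)\le U(y,s)+4m(y,s)$.
\end{lemma}
\begin{proof}
Let $U''$ be the potential of the part of $\mu$ outside $B_{s/2}(y)$. For $\delta>0$, the function $U''+\delta U-\delta|\cdot-y|^2$ is strictly superharmonic on the leaves and tends to $+\infty$ at $S$. So it attains its minimum over $\cL\cap\overline B_s(y)$ at a point $z$ with $|z-y|=s$, and $U''(z)\le U''(y)+O(\delta)$. Therefore
$$
U(z)-U(y,s)\le\mu(B_{s/2}(y))\log3+\int_{|w-y|\ge s/2}\frac{s}{|y-w|}\,d\mu(w)+O(\delta)\le3m(y,s)+O(\delta).
$$
If $\mu\neq0$ we take $\delta$ small. If $\mu=0$ the inequality is trivial.
\end{proof}

\section{Oscillation of the normal}\label{s3}

Stability is not used in this section.

\begin{definition}
Let $\cL$ be a minimal lamination of an open subset of $B_1$. A \emph{barrier} is a continuous function $W:\cL\to[0,\infty)$, smooth and superharmonic on the leaves, such that $\{W\le1\}\cap\overline B_\rho$ is compact for every $\rho<1$.
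\end{definition}

\begin{lemma}\label{twopoint}
For each $\gamma\in(0,1)$ there are $\varepsilon_\gamma\in(0,\frac1{10})$ and $C_\gamma$ with the following property. Let $W$ be a barrier for $\cL$, and suppose that on $\{W\le1\}$ the normal makes an angle at most $\varepsilon_\gamma$ with the vertical. Then
$$
|g(x)-g(y)|\le C_\gamma|x-y|^\gamma+W(x)+W(y)\qquad\text{for }x,y\in\{W\le1\}\cap B_{1/2}.
$$
\end{lemma}
\begin{proof}
For $\xi=(\xi',\xi_3)\in\R^2\times\R$, put
$$
\omega(\xi)=(|\xi'|^2+\kappa^2\xi_3^2)^{\gamma/2}+(\xi_3^2+\kappa^2|\xi'|^2)^{\gamma/2}.
$$
Suppose $|\xi'|\le|\xi_3|=1$. The second $\xi_3$-derivative of the first term is at most $\gamma\kappa^\gamma$, and that of the second term tends uniformly to $\gamma(\gamma-1)$ as $\kappa\to0$. By homogeneity and the symmetry between $|\xi'|$ and $|\xi_3|$, we can therefore fix $\kappa,c>0$ so that
\begin{equation}\label{conc}
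D^2\omega(\xi)(f,f)\le-c|\xi|^{\gamma-2},\qquad\text{where }
f=\begin{cases}(0,0,1)&\text{if }|\xi_3|\ge|\xi'|,\\ (\xi'/|\xi'|,0)&\text{if }|\xi_3|<|\xi'|.\end{cases}
\end{equation}

Let $\delta>0$ and define
$$
u(x,y)=|g(x)-g(y)|-W(x)-W(y)-\delta,\qquad h(x,y)=\big(\tfrac9{16}-|x|^2\big)\big(\tfrac9{16}-|y|^2\big).
$$
It suffices to bound $hu/\omega(x-y)$ from above, independently of $\delta$, for $x\ne y$ in the compact set $\{W\le1\}\cap\overline B_{3/4}$. Suppose the supremum $F$ is positive. We have $u<0$ near the diagonal and wherever $W(x)=1$ or $W(y)=1$. So $F$ is attained at a pair $x\neq y$ with $h>0$, $W(x),W(y)<1$ and $g(x)\ne g(y)$. Put $\xi=x-y$ and $d=|\xi|$.

Given orthonormal tangent bases $e_1,e_2$ at $x$ and $e_1',e_2'$ at $y$, we move the two points along their leaves by
$$
t\in\R^2\mapsto\big(\exp_x(t_1e_1+t_2e_2),\ \exp_y(t_1e_1'+t_2e_2')\big).
$$
Let $\Delta_t$ be the Laplacian in $t$ at $t=0$. Since $g$ is harmonic and $W$ is superharmonic, $\Delta_tu\ge0$. By minimality,
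$$
\Delta_t\,\omega(x-y)=\sum_{i=1}^2D^2\omega(\xi)(v_i,v_i),\qquad v_i=e_i-e_i'.
$$

If $|\xi_3|\ge|\xi'|$, take $e_1=e_1'$ in the intersection of the two tangent planes, $e_2=N(x)\times e_1$ and $e_2'=N(y)\times e_1$. Then $v_1=0$, and $v_2$ is parallel to the nearly vertical vector $N(x)+N(y)$. If $|\xi_3|<|\xi'|$, choose the bases so that $v_1=2f+O(\varepsilon_\gamma)$ and $v_2=O(\varepsilon_\gamma)$. Put $a^2=|v_1|^2+|v_2|^2$. In both cases, if $\varepsilon_\gamma$ is small, \eqref{conc} gives
$$
\Delta_t\omega\le-c\,\frac{a^2}{d^2}\,\omega,\qquad|\nabla_t\omega|\le C\,\frac ad\,\omega,\qquad|g(x)-g(y)|\le Ca.
$$
Since $u\le F\omega/h$ with equality at $t=0$, we have $\Delta_t(\omega/h)\ge0$. Thus
$$
c\,\frac{a^2}{d^2}\le\frac{Ca}{dh}+\frac C{h^2}.
$$
Hence $ah\le Cd$, and $F\le Cd^{1-\gamma}\le C$.
\end{proof}

From now on we fix $\varepsilon_0:=\varepsilon_{1/2}$. The next lemma removes the terms $W(x)$ and $W(y)$ when $W$ is the potential of a small measure. It concerns the following situation:
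\begin{equation}\label{setting}
\left\{\begin{array}{l}
\nu\text{ is carried by }\overline B_2\text{ and adapted to }\cL\text{ in }B_1,\quad W(x)=\int\log\frac4{|x-w|}\,d\nu(w),\\[1mm]
\text{and on }\cL\cap B_1\cap\{W\le1\}\text{ the normal is within }\varepsilon_0\text{ of the vertical.}
\end{array}\right.
\end{equation}

\begin{lemma}\label{twoconst}
There are absolute constants $\sigma_*,C>0$ with the following property. Assume \eqref{setting} and $\|\nu\|\le\sigma$, where $0<\sigma\le\sigma_*$. If $x,y\in\cL\cap B_{1/4}$ satisfy $W(x),W(y)\le\frac12$ and $|x-y|\le2\sigma$, then $|g(x)-g(y)|\le C\sigma^{1/8}$.
\end{lemma}
\begin{proof}
Put $t=\sigma\log(8/\sigma)$, which we may assume to be less than $\frac15$, and let
$$Y=\cL\cap B_{4\sigma}(x)\cap\{W\le5t\}.$$
By lemma \ref{twopoint} there is $g_0\in\C$, with $|g_0|\le\frac14$, such that $|g-g_0|\le\beta:=C\sigma^{1/2}<1$ on $Y$.

Write $W=W'+W''$, where $W'$ comes from the part of $\nu$ in $B_{\sigma/2}(x)$. Both terms are nonnegative. Moreover $W''(x)\le t$, and $W'\le t$ on $\partial B_\sigma(x)$. On the compact set $\cL\cap\overline B_\sigma(x)\cap\{W\le1\}$ consider
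$$
\Phi=\log|g-g_0|+\Big(1-W'-\frac{W''}{4t}\Big)\log\frac1\beta,
$$
which is subharmonic on the leaves. We have $\Phi\le0$ wherever $W'+W''/(4t)\ge1$, and in particular where $W=1$. All other points of this set on $\partial B_\sigma(x)$ belong to $Y$, so $\Phi\le0$ there as well.

The function $\Phi+\delta|\cdot-x|^2$ has no interior maximum. Letting $\delta\to0$ we obtain $\Phi(x)\le0$. At $x$ the bracket is at least $\frac14$, so $|g(x)-g_0|\le\beta^{1/4}$. The same argument applies to $y$, with the same $Y$ and $g_0$.
\end{proof}

\begin{definition}
Let $\mu$ be adapted to $\cL$ in $B_r(x)$ and let $L>0$. The ball $B_r(x)$ is \emph{$L$-flat} if $\angle(y,z)\le\varepsilon_0$ for all $y,z\in\cL\cap B_r(x)$ with $U(y),U(z)\le U(x,r)+L$.
\end{definition}

\begin{remark}\label{reduce}
Suppose $B_r(x)$ is $L$-flat and $m(x,r)\le L/72$. Rescale the ball to $B_1$, and let $\nu$ be $\frac3{2L}$ times the restriction of $\mu$ to $B_2$. By \eqref{der} and \eqref{loc}, after a rotation we are in the situation \eqref{setting}, with $\|\nu\|\le5m(x,r)/L$. Moreover $W\le\frac12$ wherever $U\le U(x,r)+L/4$.
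\end{remark}

Lemma \ref{twoconst} therefore has the following scale invariant form.

\begin{corollary}\label{improve}
There are absolute constants $\sigma_{**},C_*>0$ with the following property. Suppose $B_r(x)$ is $L$-flat and $m(x,r)\le\sigma L$, where $0<\sigma\le\sigma_{**}$. Then $\angle(y,z)\le C_*\sigma^{1/8}$ for all $y,z\in\cL\cap B_{\sigma r}(x)$ with $U(y),U(z)\le U(x,r)+L/4$.
\end{corollary}

\section{Limits of laminations with exceptional sets of small capacity}\label{s4}

\subsection{The limit is a minimal lamination}

In the next proposition no curvature bound is available, and the leaves may be infinitely sheeted around an increasingly dense set. So we do not pass to the limit in individual leaves. We pass to the limit in the maximum principle, and use it to construct the leaves.

\begin{proposition}\label{compact}
Let $\cL_j,\nu_j,W_j$ satisfy \eqref{setting}, with $\|\nu_j\|\to0$ and $\cL_j\to\cK$ in $B_1$. Then $\cK$ is a minimal lamination in a neighbourhood of the origin. In this neighbourhood, if $x_j\in\cL_j$, $x_j\to x$ and $W_j(x_j)\le\frac12$, the tangent planes of $\cL_j$ at $x_j$ converge to that of $\cK$ at $x$.
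\end{proposition}
\begin{proof}
The tangent planes of a lamination are determined by the underlying set, so we may pass to subsequences. Write $g_j$ for the function $g$ on $\cL_j$.

\medskip
{\bf Step 1: the limiting plane field.}
By lemma \ref{twoconst} and a diagonal argument, there is a continuous function $g$ on $\cK\cap B_{1/4}$ such that
$$
g_j(x_j)\to g(x)\qquad\text{whenever }x_j\to x\text{ and }W_j(x_j)\le\tfrac12 .
$$
Such sequences exist for every $x\in\cK\cap B_{1/4}$. Indeed, choose $0<\tau_j\to0$ with $\|\nu_j\|\le\tau_j^2$. Lemma \ref{good}, with $s=\tau_j$, gives points $x_j\in\cL_j$ with
\begin{equation}\label{typical}
x_j\to x,\qquad W_j(x_j)\le\tau_j^2\big(\log(4/\tau_j)+4\big)=o(\tau_j).
\end{equation}

Fix $\gamma<1$. In a small ball about a point of $\cK\cap B_{1/4}$, and for large $j$, the normals on $\{2W_j\le1\}$ lie within $\varepsilon_\gamma$ of a fixed direction. Apply lemma \ref{twopoint} in this ball with the barrier $2W_j$, and use \eqref{typical}. It follows that $g$ is locally $\gamma$-H\"older for every $\gamma<1$.

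\medskip
{\bf Step 2: a maximum principle on $\cK$.}
Let $Z\subset B_{1/4}$ be compact, and let $\Phi(x,\zeta)$ be continuous with values in $[-\infty,\infty)$. Suppose that the maximum of $\Phi(x,g(x))$ on $\cK\cap Z$ is finite and is attained only in the interior of $Z$. Let $x_j$ maximize
$$
\Phi(x,g_j(x))-W_j(x)/\tau_j\qquad\text{on }\cL_j\cap Z\cap\{W_j\le\tfrac12\}.
$$
By \eqref{typical}, $W_j(x_j)\to0$, and a subsequence of $x_j$ converges to a maximum point on $\cK\cap Z$. For large $j$, the point $x_j$ is thus a local maximum along its leaf. If $\Phi$ is smooth where it is finite, the superharmonicity of $W_j$ gives
\begin{equation}\label{mp}
\Delta\big[\Phi(\cdot,g_j)\big](x_j)\le0 .
\end{equation}

The same argument applies to functions of a pair of points, with the penalty $(W_j(x)+W_j(y))/\tau_j$. It gives $\Delta_t\Phi\le0$ when each point is moved by its exponential map composed with a conformal linear map of $t\in\C$ into its tangent plane. The two linear maps may have different scale factors.

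\medskip
{\bf Step 3: $g$ is Lipschitz on $\cK\cap B_{1/6}$.}
For $x,y\in\overline B_{1/5}$ put $d=|x-y|$ and $h=(\frac1{25}-|x|^2)(\frac1{25}-|y|^2)$. For $\gamma\in[\frac12,1)$ consider
$$
\Phi=\log|g(x)-g(y)|-\gamma\log d+Kd+\log h,
$$
where $K$ will be chosen independently of $\gamma$. We may assume that $g$ is not constant on $\cK\cap B_{1/5}$. By Step 1, $\Phi\to-\infty$ uniformly as $d\to0$. So Step 2 applies on $\{d\ge d_0\}$ for a small $d_0>0$.

We compute at a pair of points on $\cL_j$ with different tangent planes. There is an orthonormal basis $e,f,n$ of $\R^3$ such that $(e,cf+sn)$ and $(e,cf-sn)$ are positively oriented tangent bases at the two points. Here $c^2+s^2=1$, and $|s|\le\frac1{10}$ is comparable to $|g_j(x)-g_j(y)|$. Put $\phi^\pm=e-i(cf\pm sn)$. For $a^\pm\in\C$, move the two points with velocities $\re(ta^+\phi^+)$ and $\re(ta^-\phi^-)$.

Since $g_j$ is holomorphic, $\Delta_t\log|g_j(x)-g_j(y)|=0$. With $V=a^+\phi^+-a^-\phi^-$ and $\xi=(x-y)/d$, we have
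$$
\Delta_t\log d=\frac{|V|^2-2|V\cdot\xi|^2}{d^2},\qquad\Delta_td=\frac{|V|^2-|V\cdot\xi|^2}{d}.
$$
The complex span of $\phi^+,\phi^-$ has the orthogonal basis $e-icf,\ n$. Choose $a^\pm$ so that $V$ is the orthogonal projection of $\xi=\xi_1e+\xi_2f+\xi_3n$ onto this span. Then $|a^\pm|\le1+|\xi_3/s|$, and
$$
V\cdot\xi=|V|^2=p:=\xi_3^2+\frac{\xi_1^2+c^2\xi_2^2}{1+c^2},\qquad|2p-1-\xi_3^2|\le s^2 .
$$
The inequality $\Delta_t\Phi\le0$ now reads
\begin{equation}\label{lip}
\frac{\gamma\,p(2p-1)}{d^2}+\frac{Kp(1-p)}{d}\le\frac C{h^2}\Big(1+\frac{\xi_3^2}{s^2}\Big).
\end{equation}
It involves only the two points and their tangent planes. Hence it holds also at a maximum pair on $\cK$.

By Step 1 we can fix $K$ so that $s^2\le Kd/32$ for all pairs in $\cK\cap\overline B_{1/5}$. Note that $\frac14\le p\le1$. If $\xi_3^2\ge2s^2$, the left side of \eqref{lip} is at least $\xi_3^2/(16d^2)$. If $\xi_3^2<2s^2$, then $p\le\frac34$, and the left side is at least $-s^2/d^2+K/(16d)\ge s^2/d^2$. In both cases $|s|h\le Cd$. So $\max\Phi$ is bounded independently of $\gamma$, and we let $\gamma\to1$.

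\medskip
{\bf Step 4: invariance.}
Suppose the closure of a ball centred at $a$ meets $\cK$ only at a boundary point $x\in B_{1/6}$. Then $x-a$ is orthogonal to the plane defined by $g(x)$. Otherwise, for large $k$, the Hessian of $|\cdot-a|^{-k}$ at $x$ would have positive trace on this plane, contradicting \eqref{mp}.

The theorem of Bony and Brezis \cite{Bony,Bre} says that a closed set is invariant under the flow of a Lipschitz vector field which is orthogonal to all such exterior normals. Extend the slopes of the planes \eqref{plane} from $\cK\cap B_{1/6}$ to Lipschitz functions $p_1,p_2$ on $\R^3$. Then the fields $\partial_i+p_i\partial_3$, and their linear combinations, preserve $\cK$ in $B_{1/6}$. The same holds locally in slightly rotated coordinates.

\medskip
{\bf Step 5: blow-ups of $g$ are holomorphic.}
Let $y_k\in\cK\cap\overline B_{1/8}$ and $r=r_k\to0$. Take coordinates $(z,x_3)$ centred at $y_k$ in which the plane at $y_k$ is horizontal, and define $g$ in these coordinates. By Steps 3 and 4, over each point $rz$, with $z$ in a bounded set, there is a point of $\cK$ of height $O(r^2)$. Along a subsequence there is thus a Lipschitz function $G:\C\to\C$ such that
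\begin{equation}\label{blow}
r^{-1}g(rz,x_3)=G(z)+o(1)\qquad\text{for }(rz,x_3)\in\cK,\ |x_3|\le r^{5/4},
\end{equation}
locally uniformly in $z$.

We claim that $\re(qG)$ is subharmonic for every complex polynomial $q$ of degree at most one. If not, there is a smooth $\varphi$ such that $\re(qG)-\varphi$ has a strict local maximum at a point $z_0$ with $\Delta\varphi(z_0)<0$. For a small fixed $\rho$, consider
$$
\Phi=\re\Big(q\Big(\frac zr\Big)\frac gr\Big)-\varphi\Big(\frac zr\Big)+\frac{|g|^2}r-\frac{x_3^2}{r^3}
\quad\text{on }Z=\Big\{\Big|\frac zr-z_0\Big|\le\rho,\ |x_3|\le r^{5/4}\Big\}.
$$
By \eqref{blow}, for large $k$ its maximum points on $\cK\cap Z$ are interior, and at these points $z/r\to z_0$. Apply Step 2 with $k$ fixed. At the resulting points of $\cL_j$ we have $|g_j|\le Cr$ for large $j$. Therefore $|\nabla x_3|\le Cr$. The complex bilinear product satisfies $|\nabla z\cdot\nabla g_j|\le Cr|\nabla g_j|$, because $g_j$ is holomorphic and so the product vanishes when the tangent plane is horizontal. Since $z$, $x_3$ and $g_j$ are harmonic,
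$$
r^2\Delta\Phi\ge-Cr|\nabla g_j|-\Delta\varphi(z_0)-o(1)+2r|\nabla g_j|^2-Cr\ge-\Delta\varphi(z_0)-o(1),
$$
where $o(1)\to0$ as $k\to\infty$. This contradicts \eqref{mp} and proves the claim.

It follows that $G$ and $zG$ are harmonic. Since $\Delta(zG)=z\Delta G+4\partial_{\bar z}G$, the function $G$ is holomorphic.

\medskip
{\bf Step 6: the leaves.}
Starting at $y\in\cK\cap\overline B_{1/8}$, lift the boundary of a horizontal coordinate square of side $r$ by the flows of Step 4. The lift lies in $\cK$ and ends at $y+(0,0,\theta)$, with $|\theta|\le Cr^2$. We claim that $\theta=o(r^2)$, uniformly in $y$.

To see this, take sequences $y_k,r_k$ and use the coordinates of Step 5. The lifts have height $O(r^2)$. After division by $r$, a subsequence of their projections converges uniformly, with bounded lengths, to a closed curve. By \eqref{plane} and \eqref{blow}, the total change of height divided by $r^2$ tends to $-2\re\oint G\,dz=0$. This proves the claim.

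Now divide a small rectangle with commensurable sides into $O(r^{-2})$ squares of side $r$, and move a path across one square at a time. Each move changes the end point of the lift by $o(r^2)$, since the flows are Lipschitz and the paths have bounded length. Letting $r\to0$, we see that the two flows commute on $\cK$.

Hence through each point of $\cK$ near the origin there passes a $C^{1,1}$ graph over a fixed disc, contained in $\cK$ and tangent to the planes \eqref{plane}. By uniqueness of the flows, two such graphs are equal or disjoint. Apply Step 5 at a point where one of these graphs is twice differentiable. Then $G$ is linear and holomorphic, which means that the mean curvature vanishes there. So the graphs solve the minimal surface equation almost everywhere, and are smooth and minimal.
\end{proof}

\subsection{The limit is stable}

\begin{proposition}\label{stable}
Let $\cK$ be a minimal lamination of an open set $O$. Suppose that in each open $O'\Subset O$, for large $j$, the measure $\mu_j$ is adapted to a stable minimal lamination $\cL_j$. Assume that $\cL_j\to\cK$ in $O$ and that $m_j(0,1)$ is bounded. Assume also that, for some $\lambda_j\to\infty$, the tangent planes converge along all sequences
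$$
x_j\in\cL_j,\qquad x_j\to x\in O,\qquad U_j(x_j)\le U_j(0,1)+\lambda_j .
$$
Then $\cK$ is stable.
\end{proposition}
\begin{proof}
By theorem \ref{known}(iii) we need only consider a leaf $M$ which is not a limit leaf. Let $D\Subset D'\Subset M$ be connected smooth domains. Choose a compact tubular neighbourhood $\cT\subset O$ of $\overline{D'}$, with projection $\pi$, such that $\cT\cap\cK=\overline{D'}$. Let $\cT_0$ be the tube of half the width over $\overline D$. The points of $\cL_j\cap\cT_0$ converge uniformly to $\overline D$. Define the compact set
$$
E_j=\pi\big(\{x\in\cT_0:U_j(x)\ge U_j(0,1)+\lambda_j\}\big).
$$

\emph{Cut-off functions.}
Fix $R>1+\operatorname{diam}\cT$. Since $\pi$ is Lipschitz and $m_j(0,1)$ is bounded,
$$
U_j(x)-U_j(0,1)\le\int_{\cT}\log\frac R{|\pi x-\pi w|}\,d\mu_j(w)+C\qquad\text{on }\cT_0 .
$$
By monotone convergence and the compactness of $E_j$, for large $j$ there is $\delta_j\in(0,1)$ such that
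$$
v_j(y)=\frac2{\lambda_j}\int_{\cT}\log\frac{R}{(\delta_j^2+|y-\pi w|^2)^{1/2}}\,d\mu_j(w)>1\qquad\text{on }E_j .
$$
The functions $v_j$ are smooth, nonnegative and superharmonic on $D'$, and they tend to zero in $L^1(D')$. Put $f_j=\min(v_j,1)$. Then $\Delta(f_j-\frac12f_j^2)\le-|\nabla f_j|^2$, so $\nabla f_j\to0$ in $L^2(D)$. Thus $\chi_j=1-f_j$ vanishes near $E_j$, and $\chi_j\to1$ in $H^1(D)$.

\emph{The top sheet.}
Let $G_j$ be the set of points of $D\setminus E_j$ whose fibre in $\cT_0$ meets $\cL_j$. Over $D\setminus E_j$ the set $\cL_j\cap\cT_0$ is closed, and its tangent planes converge uniformly to those of $D$. So for large $j$ the set $G_j$ is both open and closed in $D\setminus E_j$. Hence $\chi_j{\bf1}_{G_j}$ is locally Lipschitz, and its gradient tends to zero in $L^2(D)$.

We show that it tends to $1$. Fix $x\in D$ and a small $\rho>0$. By lemma \ref{good}, applied to the closure of a leaf, each leaf of $\cL_j$ passing near $x$ leaves $B_\rho(x)$. So $\pi(\cL_j\cap\cT_0)$ contains an arc of diameter bounded below, lying in a fixed coordinate square of $D$. In one of the two coordinate directions, the segments crossing the square which meet this arc form a set of measure bounded below. Since $\chi_j\to1$ in $H^1$, we have $\chi_j>\frac12$ along all these segments, except for a set of measure $o(1)$. The remaining segments avoid $E_j$ and therefore lie in $G_j$. So $|G_j|$ is bounded below, and the Poincar\'e inequality gives $\chi_j{\bf1}_{G_j}\to1$ in $H^1(D)$.

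If $M$ is one-sided, we now lift everything to its two-sided cover. Over each point of $G_j$, select the point of $\cL_j\cap\cT_0$ which is highest in the direction of the unit normal $N$. Since the local graphs of $\cL_j$ are disjoint, these points form a smooth single-valued minimal graph $\Sigma_j$ over $G_j$. It is stable by theorem \ref{known}(i). Its metric and its unit normal $N_j$ converge uniformly to those of $D$.

Let $\varphi\in C_c^\infty(D)$ and $\zeta_j=\varphi\chi_j{\bf1}_{G_j}$. Stability gives
$$
\int_{\Sigma_j}|\nabla(\zeta_jN_j)|^2=\int_{\Sigma_j}\big(|\nabla\zeta_j|^2+|A|^2\zeta_j^2\big)\le2\int_{\Sigma_j}|\nabla\zeta_j|^2 .
$$
We have $\zeta_j\to\varphi$ in $H^1$ and $\zeta_jN_j\to\varphi N$ in $L^2$. By lower semicontinuity, $\int_D|\nabla(\varphi N)|^2\le2\int_D|\nabla\varphi|^2$, which is \eqref{stab}.
\end{proof}

\section{Self-improvement of flatness}\label{s5}

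To apply proposition \ref{compact} we need a ball of fixed size which is $L$-flat with $L$ very large. The following result obtains one from $1$-flatness at all small scales.

\begin{proposition}\label{self}
There is an absolute constant $\eta\in(0,1)$ with the following property. Let $\mu$ be adapted to $\cL$ in $B_4$ and let $\lambda\ge6$. Assume that for all $x\in B_2$ and $0<r\le1$:
\begin{enumerate}
\item[{\rm\bf(i)}] $m(x,r)\le\eta$;
\item[{\rm\bf(ii)}] if $U(x,r)\le U(0,1)+\lambda$, then $B_r(x)$ is $1$-flat.
\end{enumerate}
Then $\angle(y,y')\le\varepsilon_0$ for all $y,y'\in\cL\cap B_{\eta/4}$ with $U(y),U(y')\le U(0,1)+\lambda/6$.
\end{proposition}
\begin{proof}
Subtract a constant so that $U(0,1)=0$. For $k\ge0$ put
$$
L_k=2^k,\qquad\sigma_k=\eta/L_k,\qquad r_0=1,\qquad r_{k+1}=\sigma_kr_k/4,\qquad R_k=1+\sum_{i>k}r_i<2 .
$$
We take $\eta\le\sigma_{**}$ so small that $\sigma\log(8/\sigma)+6\sigma\le\frac18$ for all $\sigma\le\eta$. Two further smallness conditions appear below.

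For $y\in\cL\cap B_2$ and $0\le s\le1$, call $z\in\cL$ a \emph{companion} of $(y,s)$ if
$$
|z-y|\le3s\qquad\text{and}\qquad U(z)\le U(y,s)+6\eta .
$$
The point $y$ is a companion of $(y,0)$. For $s>0$, lemma \ref{good} provides a companion of $(y,s)$. By \eqref{der}, that point is also a companion of $(y',s)$ whenever $|y-y'|\le2s$.

We prove the following statement by induction on $k$.

\smallskip
$(F_k)$\quad If $|x|<R_k$, $r\le r_k$ and $U(x,r)+2L_k\le\lambda$, then $B_r(x)$ is $L_k$-flat.
\smallskip

The statement $(F_0)$ follows from (ii). Next, $(F_k)$ has the following consequence.

\smallskip
$(G_k)$\quad Let $y\in\cL$, $|y|<R_k$ and $U(y)+2L_k\le\lambda$. Let $0\le s'<s\le r_{k+1}$ with $U(y,s')\le U(y,s)+L_k/8$. Then $\angle(z,z')\le C_*\sigma_k^{1/8}$ for all companions $z$ of $(y,s)$ and $z'$ of $(y,s')$.
\smallskip

Indeed, put $r=4s/\sigma_k\le r_k$. The ball $B_r(y)$ is $L_k$-flat by $(F_k)$, and $z,z'\in B_{\sigma_kr}(y)$. By \eqref{der},
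$$
U(z),\,U(z')\le U(y,r)+\eta\log(4/\sigma_k)+L_k/8+6\eta\le U(y,r)+L_k/4 .
$$
So corollary \ref{improve} applies.

Now assume $(F_k)$, and let $B_r(x)$ be as in $(F_{k+1})$. Let $y,y'\in\cL\cap B_r(x)$ satisfy $U(y),U(y')\le U(x,r)+2L_k$. Then
$$
|y|<R_k,\qquad U(y)+2L_k\le\lambda,\qquad U(y)-U(y,r)\le2L_k+\eta .
$$
So we can pass from scale $r$ to scale $0$ by at most $17$ applications of $(G_k)$. The same holds for $y'$, and $(y,r)$ and $(y',r)$ have a common companion. Hence $\angle(y,y')\le34C_*\eta^{1/8}\le\varepsilon_0$ if $\eta$ is small. This proves $(F_{k+1})$.

Finally, choose $n$ with $\lambda/6\le L_n\le\lambda/3$. Let $y\in\cL\cap B_{r_1}$ satisfy $U(y)\le L_n$, and let $z_k$ be a companion of $(y,r_k)$. For $k<n$ we have
$$
U(y,r_{k+2})-U(y,r_{k+1})\le\eta\log(8/\sigma_k)\le L_k/8,
$$
so $(G_k)$ gives $\angle(z_{k+1},z_{k+2})\le C_*\sigma_k^{1/8}$. Also $U(y)-U(y,r_{n+1})\le L_n+\eta$, so at most nine applications of $(G_n)$ lead from $z_{n+1}$ to $y$. Altogether, if $\eta$ is small,
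$$
\angle(y,z_1)\le9C_*\sum_{k\ge0}\sigma_k^{1/8}\le\varepsilon_0/2 .
$$
For two such points $y,y'$ we can use the same $z_1$. Since $r_1=\eta/4$, the proposition follows.
\end{proof}

\section{Removability of polar sets}\label{s6}

\subsection{Descent to smaller balls}

\begin{proposition}\label{descent}
There is an absolute constant $\Lambda\ge1$ with the following property. Let $\mu$ be adapted to a stable minimal lamination $\cL$ in $B_{2\Lambda r}(x)$. Suppose that $m(x,r)\le L$ and that $B_r(x)$ is not $L$-flat. Then there is a ball $B_{r'}(x')$ which is not $(L/2)$-flat and satisfies
$$
|x'-x|\le\Lambda r,\qquad r'\le r/2,\qquad m(x',r')\le L/2,\qquad U(x',r')\le U(x,r)+\Lambda L .
$$
\end{proposition}
\begin{proof}
Suppose that $\cL_j,\mu_j$ give a counterexample for $\Lambda=j$. After a translation, a dilation and a multiplication of $\mu_j$ by a constant, we have $x=0$, $r=1$ and $L=2$. Thus $m_j(0,1)\le2$, and there are points $y_j,y_j'\in\cL_j\cap B_1$ with
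\begin{equation}\label{rough}
U_j(y_j),\,U_j(y_j')\le U_j(0,1)+2,\qquad\angle(y_j,y_j')>\varepsilon_0 .
\end{equation}
Moreover, a ball $B_{r'}(x')$ is $1$-flat whenever
\begin{equation}\label{allflat}
|x'|\le j,\qquad r'\le\tfrac12,\qquad m_j(x',r')\le1,\qquad U_j(x',r')\le U_j(0,1)+2j .
\end{equation}
Along a subsequence, $\cL_j\to\cK$ in $\R^3$ and $\mu_j$ converges vaguely to a Radon measure $\mu_\infty$. The set
$$
P=\{p\in\R^3:\mu_\infty(\{p\})\ge\eta/2\}
$$
is locally finite.

Let $x_0\notin P$, and choose $\rho>0$ with $\mu_\infty(\overline B_\rho(x_0))<\eta/2$. For $\delta<\rho/4$, $x'\in B_{2\delta}(x_0)$ and $r'\le\delta$,
$$
m_j(x',r')\le\mu_j(B_\rho(x_0))+C(x_0,\rho)\,\delta\,m_j(0,1).
$$
We fix $\delta\le\frac12$ so that this is at most $\eta$ for large $j$. For fixed $x_0$ and $s>0$, the difference $U_j(x_0,s)-U_j(0,1)$ is bounded in $j$. By \eqref{allflat}, proposition \ref{self} therefore applies at scale $\delta$ with $\lambda=2j-O(1)$. It shows that $B_{\eta\delta/4}(x_0)$ is $(j/4)$-flat for large $j$.

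By remark \ref{reduce} and proposition \ref{compact}, $\cK$ is a minimal lamination near $x_0$. There the tangent planes converge along all sequences with $U_j\le U_j(0,1)+\sqrt j$. (The rotations in remark \ref{reduce} depend on $j$, but they converge along subsequences.) By proposition \ref{stable}, $\cK\setminus P$ is a stable minimal lamination of $\R^3\setminus P$. By corollary \ref{discrete}, all its tangent planes are parallel.

We may assume that $y_j\to y$ and $y_j'\to y'$. Neither limit lies in $P$. Indeed, the integrand in
$$
U_j(y_j)-U_j(0,1)=\int\log\frac{1+|w|}{|y_j-w|}\,d\mu_j(w)
$$
is nonnegative, and the integral would tend to $+\infty$ if $\mu_\infty$ had an atom at $y$. So the tangent planes at $y_j$ and $y_j'$ converge to parallel planes. This contradicts \eqref{rough}.
\end{proof}

\subsection{Proof of theorem \ref{main}}

Let $a\in S$ and $\overline B_R(a)\subset\Omega$. Let $\mu$ be given by lemma \ref{evans} for $S\cap\overline B_R(a)$; it is adapted to $\cL$ in $B_R(a)$. Put $r=R/(4\Lambda)$. We claim that
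\begin{equation}\label{flat}
\angle(y,y')\le\varepsilon_0\qquad\text{for all }y,y'\in\cL\cap B_r(a).
\end{equation}

Suppose not. Since $U$ is finite on $\cL$, the ball $B_r(a)$ is not $L$-flat for some $L\ge m(a,r)$. Repeated application of proposition \ref{descent} gives balls $B_{r_k}(x_k)$ which are not $(2^{-k}L)$-flat and satisfy
$$
r_k\le2^{-k}r,\qquad|x_{k+1}-x_k|\le\Lambda r_k,\qquad U(x_k,r_k)\le U(a,r)+2\Lambda L .
$$
All the balls $B_{2\Lambda r_k}(x_k)$ lie in $B_R(a)$, and $x_k$ converges to a point $x_\infty\in\overline B_{R/2}(a)$. So there are points $y_k,y_k'\in\cL$, converging to $x_\infty$, with
$$
\angle(y_k,y_k')>\varepsilon_0\qquad\text{and}\qquad U(y_k)\le U(a,r)+(2\Lambda+1)L .
$$
By lower semicontinuity $U(x_\infty)<\infty$, and hence $x_\infty\notin S$. But then $x_\infty\in\cL$, and the tangent plane of $\cL$ is continuous at $x_\infty$. This contradiction proves \eqref{flat}.

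By \eqref{flat}, the ball $B_r(a)$ is $j$-flat for every $j$. Apply remark \ref{reduce} and proposition \ref{compact} to the constant sequence $\cL_j=\cL$, whose limit is the closure $\overline\cL$. It follows that $\overline\cL$ is a minimal lamination near $a$, and hence in all of $\Omega$.

To see that it is stable, let $O\Subset\Omega$. Apply proposition \ref{stable} to the constant sequence, with the measure of lemma \ref{evans} for $S\cap\overline O$ (or the zero measure if this set is empty). Finally, if $\Omega=\R^3$, the leaves of $\overline\cL$ are complete and stable, so they are parallel planes. \qed

\section{Examples and applications}\label{s7}

\subsection{Polar singular sets}

\begin{proof}[Proof of theorem \ref{conj}(i)]
By theorem \ref{known}(ii), $|A|\le C/\operatorname{dist}(\cdot,S)$ on $M$. So near each point of $\R^3\setminus S$ the surface consists of disjoint graphs of uniform size, and its closure in $\R^3\setminus S$ is a minimal lamination. One leaf is $M$ and the others are limit leaves, so the lamination is stable. By theorem \ref{main}, $M$ lies in a plane $\Pi$. Since $M$ is complete outside $S$, it is a component of $\Pi\setminus S$. A polar set has zero length, so $\Pi\setminus S$ is connected and dense in $\Pi$.
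\end{proof}

The next statements assume no stability. For countable $S$ they are due to \cite{MPR2}.

\begin{corollary}
Let $S$ be a relatively closed polar subset of an open set $\Omega\subset\R^3$.
\begin{enumerate}
\item[{\rm\bf(i)}] For any minimal lamination of $\Omega\setminus S$, the union of the limit leaves extends to a minimal lamination of $\Omega$. On it, $|A|\le C/\operatorname{dist}(\cdot,\partial\Omega)$ with an absolute constant $C$.
\item[{\rm\bf(ii)}] Every minimal foliation of $\Omega\setminus S$ extends to a minimal foliation of $\Omega$.
\end{enumerate}
\end{corollary}
\begin{proof}
The limit leaves form a sublamination, which is stable by theorem \ref{known}(iii). So (i) follows from theorems \ref{main} and \ref{known}(ii). In a foliation every leaf is a limit leaf, and $S$ has empty interior. This gives (ii).
\end{proof}

\subsection{Singular sets of positive capacity}

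Let $E\subset\R^2$ be any compact set of positive logarithmic capacity. Such a set can have Hausdorff dimension zero. An example is the Cantor set whose $n$-th stage has $2^n$ intervals of length $e^{-n^2}$: its natural measure has energy at most $C\sum n^22^{-n}$. If $Q$ is a square containing $E$ in its interior, the capacitary Poincar\'e inequality \cite{Maz} states that
\begin{equation}\label{poinc}
\int_Q\varphi^2\le C(E,Q)\int_Q|\nabla\varphi|^2\qquad\text{for all Lipschitz }\varphi\text{ vanishing near }E .
\end{equation}

\begin{proposition}\label{dust}
Let $\cL$ be a minimal lamination of an open set $O$ with countably many leaves. Then there is a set $S\subset\cL$, closed in $O$, which is a countable union of bi-Lipschitz copies of $E$, such that $\cL\setminus S$ is stable.
\end{proposition}
\begin{proof}
Write $\cL$ as a union of compact sets $K_1,K_2,\dots$, locally finite in $O$. We choose them so that, in suitable coordinates, $K_k$ is a disjoint union of graphs with gradient at most $1$ over a closed square $Q_k$. Each $K_k$ consists of countably many graphs, and $|A|$ is bounded on it.

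Divide $Q_k$ into squares of side $\ell_k$, and place in each of them a similar copy of the pair $(Q,E)$. Let $S_k$ be the compact set of points of $K_k$ lying over these copies of $E$, and put $S=\bigcup_kS_k$.

Let $\varphi$ be a test function on a leaf of $\cL\setminus S$, or on its two-sided cover, extended by zero. Apply \eqref{poinc}, rescaled, on each small square of each graph. If $\ell_k$ is small enough, this gives
$$
\int_{K_k}|A|^2\varphi^2\le C\ell_k^2\,\sup_{K_k}|A|^2\int_{K_k}|\nabla\varphi|^2\le2^{-k}\int|\nabla\varphi|^2 .
$$
Summing over $k$ we obtain \eqref{stab}.
\end{proof}

\begin{proof}[Proof of theorem \ref{conj}(ii)]
Take $E$ of dimension zero. The set $S$ in proposition \ref{dust} then has dimension zero as well, so it disconnects no leaf.

First let $O=\R^3$ and let $\cL$ be a catenoid. Then $M=\cL\setminus S$ is connected, embedded, two-sided, stable and complete outside $S$. Its closure is the catenoid.

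Next, Colding and Minicozzi \cite{CM} constructed a minimal lamination of $B_1\setminus\{0\}$ which does not extend across the origin. Its leaves are a flat punctured disc and two surfaces spiralling onto it. Apply proposition \ref{dust} with $O=B_1\setminus\{0\}$. The set $S\cup\{0\}$ is closed in $B_1$ and has dimension zero. On its complement we obtain a stable minimal lamination whose closure is not a lamination.
\end{proof}

\begin{remark}
The set $E$ in proposition \ref{dust} is an arbitrary planar compact set of positive capacity. So theorems \ref{main} and \ref{conj}(i) fail for every class of sets which contains such an $E$, contains the points, and is closed under countable unions and bi-Lipschitz images.
\end{remark}

\subsection{Immersed surfaces}

\begin{example}\label{imm}
Embeddedness cannot be dropped from theorem \ref{conj}(i). The Gauss map identifies the catenoid with the twice punctured unit sphere, and it turns \eqref{stab} into $2\int\varphi^2\le\int|\nabla\varphi|^2$ in the spherical metric. Remove from the catenoid a finite set $S$ whose Gauss image is sufficiently dense. By Montel's theorem, the hyperbolic area element of what remains is then at least $8$ times the spherical one. The universal cover is the hyperbolic plane, on which $\int|\nabla\varphi|^2\ge\frac14\int\varphi^2\,dA_{\rm hyp}$. So the universal cover is a stable immersed minimal surface which is complete outside the finite set $S$ and is not flat.
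\end{example}

\section{Appendix}

\subsection{Proof of lemma \ref{evans}}

This is the classical argument with Fekete points (see \cite{Ran}), which does not depend on the ambient dimension. If $K$ is finite, take the normalized counting measure. Otherwise let
$$
\kappa_n=\min\Big\{\frac1{n(n-1)}\sum_{i\ne k}\log\frac1{|x_i-x_k|}:\ x_1,\dots,x_n\in K\Big\},
$$
and let $\mu_n$ be the uniform probability measure on a minimizing $n$-tuple. If $\kappa_n$ were bounded along a subsequence, truncating the kernel would show that a weak limit of the $\mu_n$ has finite energy. Since $K$ is polar, $\kappa_n\to\infty$.

By minimality, for each $x\in K$ and each $i$,
$$
\sum_{k\ne i}\log\frac1{|x-x_k|}\ge\sum_{k\ne i}\log\frac1{|x_i-x_k|}.
$$
Averaging over $i$ shows that the potential of $\mu_n$ is at least $\kappa_n$ on $K$. Choose $n_l$ with $\kappa_{n_l}\ge2^l$, and put $\mu=\sum_{l\ge1}2^{-l}\mu_{n_l}$. Its potential is infinite on $K$. A potential is finite off the support of its measure, so the support is all of $K$. \qed

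\end{document}
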